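\documentclass[11pt]{amsproc}
\usepackage{amsmath,amssymb,bm}

\def\N{{\mathbb N}}
\def\Z{{\mathbb Z}}
\def\T{{\mathbb T}}
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\TT{{\mathcal T}}
\def\F{{\mathcal F}}
\def\e{\varepsilon}
\def\l{\lambda}
\def\n{\bm{n}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spn}{span}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]

\begin{document}

\title[Lebesgue constants and central symmetry]{Lebesgue constants of sampling and interpolation, and the central symmetry of a polytope}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Fourier sums over the dilates $nP$ of a convex polytope $P\subset\R^d$ have Lebesgue constants of order $\log^d n$. We show that operators built from point values cannot match this unless $P$ is centrally symmetric. For every other $P$, a linear operator that recovers the polynomials with spectrum in $nP$ from at most $1+\e$ samples per coefficient has norm at least $\min(n,1/\e)^\delta$, even from $C$ to $L_2$. The dimension and the slopes are arbitrary, and the dilations may be anisotropic. For lattice zonotopes, on the other hand, Lagrange interpolation attains the order $\log^d n$. In the plane this gives a complete alternative: logarithmic growth for symmetric polygons and power growth for the rest.
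\end{abstract}

\maketitle

\section{Introduction}

Let $\T^d=\R^d/\Z^d$ carry its Haar probability measure, and put $e_k(x)=e^{2\pi i(k,x)}$. A bounded set $W\subset\R^d$ determines the space
$$
\TT_W=\spn\{e_k:\ k\in W\cap\Z^d\},\qquad N_W=\dim\TT_W .
$$
There are two classical ways to project $C(\T^d)$ onto $\TT_W$. The first is the partial sum of the Fourier series. Its norm is the Lebesgue constant
$$
\mathcal L_W=\|\mathcal D_W\|_1,\qquad \mathcal D_W=\sum_{k\in W\cap\Z^d}e_k .
$$
The second is Lagrange interpolation at a set $X\subset\T^d$ of $N_W$ nodes. Its norm is the least $\Lambda$ for which
\begin{equation}\label{norming}
\|f\|_\infty\le\Lambda\max_{x\in X}|f(x)|,\qquad f\in\TT_W .
\end{equation}
We write $\Lambda_W$ for the infimum of this norm over all $X$. Averaging a projection over translations gives the first of the inequalities
\begin{equation}\label{trivial}
\mathcal L_W\le\Lambda_W\le N_W,
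\end{equation}
and Fekete points give the second. This paper is about where, between these bounds, $\Lambda_W$ lies for a polytope $W$, and about how much a few additional samples can help.

\subsection{Specifics and history}

For $d=1$ and $W=[-n,n]$ the two projections behave alike. Both $\mathcal L_W$ and $\Lambda_W$ are of order $\log n$, and interpolation at equidistant nodes is uniformly bounded from $C$ to $L_2$; see \cite[Ch.~X]{Z}. In several variables the Fourier side is governed by a theorem of Belinsky \cite{Be}.

\medskip
{\bf Theorem A.} {\it If $P\subset\R^d$ is a convex polytope with nonempty interior, then $\mathcal L_{nP}\asymp\log^d n$ as $n\to\infty$.}
\medskip

Asymptotic formulas refining it were found by Skopina \cite{S} for rational slopes, by Nazarov and Podkorytov \cite{NP} for irrational slopes in the plane, and by Kolomoitsev and Liflyand \cite{KL} for anisotropically dilated simplices. The last paper is our starting point.

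One reason for interest in such results is that they transfer to interpolation when the nodes have a lattice structure. This is how the Lissajous--Chebyshev nodes are treated in \cite{DEKL}; see also the Padua points \cite{Pad}. The spectra that arise there are centrally symmetric. For the simplex, and for lower sets in general, the available constructions give upper bounds that are powers of $N_W$; see \cite{CCS,HH}. The known lower bounds are logarithmic and hold for all projections \cite{SV}.

If more than $N_W$ samples are allowed, then stable recovery is always possible. The sparsification theorem of Batson, Spielman and Srivastava \cite{BSS} has the following consequence.

\medskip
{\bf Theorem B.} {\it For every $W$ and $0<\e\le1$ there are a set $X$ of at most $\lceil(1+\e)N_W\rceil$ points and weights $w_x\ge0$ such that}
$$
\|f\|_2^2\le\sum_{x\in X}w_x|f(x)|^2\le C\e^{-2}\|f\|_2^2,\qquad f\in\TT_W .
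$$

It is natural to ask whether a power of $1/\e$ is really needed for spaces as regular as $\TT_{nP}$. Whether the constant can stay bounded as $\e\to0$ is closely related to the existence of a Riesz basis of exponentials in $L_2(P)$. Such bases exist for symmetric lattice polygons \cite{LR} and for all zonotopes \cite{DL}. Kolountzakis \cite{Ko} showed that a non-symmetric convex body has no \emph{orthogonal} basis of exponentials. For Riesz bases, the first negative results on convex sets are very recent. They are due, independently, to Ortega-Cerd\`a \cite{OC} and Wan \cite{Wan}, whose theorems include the following.

\medskip
{\bf Theorem C.} {\it Neither a disk nor a triangle admits a Riesz basis of exponentials.}
\medskip

Huang \cite{Hu} has used results of this kind to show that stable polynomial sampling on balls requires a positive relative redundancy. Nonexistence of a Riesz basis supplies no rate of growth, however. In particular, it is compatible with $\Lambda_{nP}\asymp\log^d n$.

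\subsection{Goals and structure}

We do three things.
\begin{enumerate}
\item For every convex polytope that is not centrally symmetric, we prove a lower bound that is a power of the degree or of the inverse redundancy, whichever is smaller. It applies to all linear sampling and interpolation operators.
\item For lattice zonotopes we construct nodes whose Lebesgue constants have the order of Theorem A.
\item We combine these results into a classification of convex polygons.
\end{enumerate}

In dimension two the outcome is easy to state. {\it Let $P$ be a convex polygon with vertices in $\Z^2$. There is $\delta>0$ such that, for large integers $n$,}
$$
\Lambda_{nP}\asymp\log^2 n\quad\text{\it if $P$ is centrally symmetric},\qquad
\Lambda_{nP}\ge n^{\delta}\quad\text{\it otherwise}.
$$
Thus the optimal Lebesgue constant of interpolation detects a geometric property to which the order of $\mathcal L_{nP}$ is blind.

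Section 2 fixes the notation and states the results. Section 3 contains the proofs. The central steps there are Lemmas \ref{increment} and \ref{gain}.

\section{Notations and main results}

\subsection{Basic notations and preliminary remarks}

Throughout, $P\subset\R^d$, $d\ge2$, is a convex polytope with nonempty interior. For $\n=(n_1,\dots,n_d)\in[1,\infty)^d$, not necessarily integer, we put
$$
\n P=\{(n_1\xi_1,\dots,n_d\xi_d):\ \xi\in P\}.
$$
The letter $\sigma$ denotes $(d-1)$-dimensional area, and $\nu_F$ is the outer unit normal to a facet $F$. We denote by $F^*$ the facet with outer normal $-\nu_F$, and set $\sigma(F^*)=0$ if there is none. By Minkowski's uniqueness theorem \cite[\S8.1]{Sch}, applied to $P$ and $-P$,
\begin{equation}\label{mink}
P\text{ is centrally symmetric}\iff\sigma(F)=\sigma(F^*)\text{ for all facets }F.
\end{equation}
A \emph{lattice zonotope} is a sum of segments $[0,v_1]+\dots+[0,v_r]$ with $v_i\in\Z^d$.

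The cardinality of a finite set $X$ is $|X|$. Unless stated otherwise, the constants $c,C$ and those implied by $\lesssim$, $\asymp$ and $O$ depend only on the polytope.

\subsection{More notations and main results}

Let $X\subset\T^d$ be finite, and let $U:\C^X\to\TT_W$ be linear. For a function $f$ on $\T^d$ we write $Uf$ instead of $U(f|_X)$. We measure $U$ by the norm
$$
\|U\|=\sup\{\|Ua\|_2:\ \max_{x\in X}|a_x|\le1\},
$$
which does not exceed its norm as an operator into $C(\T^d)$. Given $\e\ge0$, we call $U$ \emph{$\e$-critical} if one of the following holds:
\begin{enumerate}
\item[(S)] $Uf=f$ for all $f\in\TT_W$, and $|X|\le(1+\e)N_W$;
\item[(I)] $(Ua)|_X=a$ for all $a\in\C^X$, and $|X|\ge(1-\e)N_W$.
\end{enumerate}
Condition (S) covers least squares and discretized Fourier sums with few nodes. Condition (I) covers interpolation at slightly fewer than $N_W$ nodes. Lagrange interpolation satisfies both with $\e=0$, in which case we read $1/\e$ as $\infty$.

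\begin{theorem}\label{main}
Suppose that $P$ is not centrally symmetric. Then there are $\delta>0$ and $C_0$, depending only on $P$, with the following property. If $W$ is a translate of $\n P$ and
$$
\mu:=\min\Big(n_1,\dots,n_d,\frac1\e\Big)\ge C_0,
$$
then every $\e$-critical operator $U$ satisfies
$$
\|U\|\ge\mu^\delta .
$$
More precisely, $\|Ue_k\|_2\ge\mu^\delta$ for some $k\in\Z^d$ with $\dist(k,W)\le\max_i n_i$.
\end{theorem}

The theorem applies in particular to the anisotropic simplices of \cite{KL}. Its first consequences concern sampling inequalities.

\begin{corollary}\label{samp}
In the setting of Theorem \ref{main}, let $|X|\le(1+\e)N_W$.

{\rm(a)} If \eqref{norming} holds, then $\Lambda\ge\mu^\delta$. In particular, $\Lambda_W\ge(\min_i n_i)^\delta$.

{\rm(b)} If $w_x\ge0$, $c_1>0$ and
$$
c_1\|f\|_2^2\le\sum_{x\in X}w_x|f(x)|^2\le c_2\|f\|_2^2,\qquad f\in\TT_W,
$$
then $c_2/c_1\ge\mu^{2\delta}$.
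\end{corollary}

So the upper bounds in \eqref{trivial} and in Theorem B are of the right kind, and only their exponents can be improved.

If $0$ is an interior point of $P$, then the Fourier sums over $nP$ converge uniformly for every H\"older function, by Theorem A and Jackson's theorem. For interpolation even convergence in the mean fails.

\begin{corollary}\label{holder}
Let $P$ and $\delta$ be as in Theorem \ref{main}, and let $0<\alpha<\min(\delta,1)$. For any Lagrange interpolation operators $I_n$ onto $\TT_{nP}$, $n\in\N$, there is $f\in C^\alpha(\T^d)$ with $\limsup_{n\to\infty}\|I_nf\|_2=\infty$.
\end{corollary}

Theorem \ref{main} also gives a quantitative form of the triangle case of Theorem C, valid for all non-symmetric polytopes.

\begin{corollary}\label{riesz}
Let $P$ and $\delta$ be as in Theorem \ref{main}, and let $\e>0$ be small enough. Suppose that $\Xi\subset\R^d$ has upper Beurling density at least $(1-\e)\vol P$, and that
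$$
\int_P\Big|\sum_{\xi\in\Xi}c_\xi e^{2\pi i(\xi,t)}\Big|^2{\rm d}t\ge A\sum_{\xi\in\Xi}|c_\xi|^2
$$
for all finitely supported $(c_\xi)$. Then $A\lesssim\e^{2\delta}$. In particular, $L_2(P)$ has no Riesz basis of exponentials.
\end{corollary}

In the opposite direction we prove the following.

\begin{theorem}\label{zon}
Let $Z=[0,v_1]+\dots+[0,v_r]\subset\R^d$ be a lattice zonotope.

{\rm(a)} If $Z$ has nonempty interior, then $\Lambda_{nZ}\asymp\log^d n$ for integers $n\ge2$.

{\rm(b)} If all $v_i$ have length at most $n$, $n\ge3$, then $\Lambda_Z\le C\log^C n$, where $C$ depends only on $r$ and $d$.
\end{theorem}

\begin{corollary}\label{plane}
Let $P$ be a convex polygon.

{\rm(a)} If the vertices of $P$ lie in $\Z^2$, then for large integers $n$ we have $\Lambda_{nP}\asymp\log^2n$ when $P$ is centrally symmetric, and $\Lambda_{nP}\ge n^\delta$ when it is not.

{\rm(b)} Let the vertices be arbitrary. If $P$ is centrally symmetric, then there are convex polygons $W_n$ at bounded Hausdorff distance from $nP$ with $\Lambda_{W_n}\le C\log^Cn$. If it is not, then every such sequence satisfies $\liminf n^{-\delta}\Lambda_{W_n}>0$.
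\end{corollary}

\begin{remark}
Two questions are not settled here. The exponent $\delta$ that the proof produces is effective but small, and we do not determine the best one. Also, for $d\ge3$ there are symmetric polytopes that are not zonotopes, such as the octahedron. Neither theorem applies to them.
\end{remark}

\section{Auxiliary results and proofs}

Here is the plan of the proof of Theorem \ref{main}. We multiply the residuals $e_j-Ue_j$ by the exponentials from a large block of frequencies. The products span a space of small dimension, because they almost vanish on $X$. To each facet we attach an entropy, which increases with the size of the block and is at most $2\log\|U\|+O(1)$. If the entropies were nearly constant between two sizes, then the facets would contribute nearly orthonormal systems to that space. Without central symmetry there is no room for all these systems. Hence the entropies gain a fixed amount at every scale.

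We first normalize the problem. Put $\l=\mu^{1/(d+1)}$. This number is large, and
\begin{equation}\label{lam}
\l\le\min_i n_i,\qquad \e\l^{d+1}\le1 .
\end{equation}
Relabel each frequency $k$ as $(\l k_1/n_1,\dots,\l k_d/n_d)$, keeping the symbols $e_k$, $\widehat f(k)$ and $\TT_W$. The frequencies now form the lattice $\Gamma=\prod_i(\l/n_i)\Z$ of density $\rho=n_1\cdots n_d/\l^d$, and $W$ is a translate of $\l P$. The cells of $\Gamma$ have sides at most $1$. Therefore every convex set $V$ of diameter $O(\l)$ satisfies
\begin{equation}\label{count}
|V\cap\Gamma|=\rho\big(\vol V+O(\l^{d-1})\big).
\end{equation}

Choose $\theta_i\in[1,2]\cap(\l/n_i)\Z$ and put
$$
\Gamma_0=\prod_i\theta_i\Z\subset\Gamma,\qquad\Omega=\prod_i[0,\theta_i).
$$
A \emph{block of order} $m\in\N$ is a set $t+m\Omega$ with $t\in\Gamma_0$. It contains $m^d$ points of $\Gamma_0$. Let $w_F\in[1,2\sqrt d]$ be the width of $\Omega$ in the direction $\nu_F$.

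From each class of parallel facets of $P$ select one of largest area, and call the resulting family $\F$. Put
$$
\alpha=\sum_{F\in\F}\sigma(F)w_F,\qquad\beta=\frac12\sum_{\text{all }F}\sigma(F)w_F .
$$
Then $\alpha\asymp1$ and $\alpha-\beta=\frac12\sum_{F\in\F}(\sigma(F)-\sigma(F^*))w_F$. By \eqref{mink}, there is $\gamma\in(0,1/4)$, depending only on $P$, such that
\begin{equation}\label{gap}
\beta\le(1-4\gamma)\alpha .
\end{equation}
This is the only use of the lack of symmetry.

Finally, define
$$
E=\{j\in\Gamma\setminus W:\ \dist(j,W)\le5\sqrt d\},\qquad L=\max_{j\in E}\|Ue_j\|_2,
$$
and put $f_j=e_j-Ue_j$ for $j\in E$. For a block $R$ and $k\in\Gamma$, define $g_k^R\in\ell_2(\Gamma_0\times E)$ by
$$
g_k^R(t,j)=\widehat{f_j}(k-t)\quad\text{for } t\in R,\qquad g_k^R(t,j)=0\quad\text{for } t\notin R.
$$
Thus $g_k^R$ lists the $k$-th Fourier coefficients of the polynomials $e_tf_j$. For a given $R$, only finitely many of these vectors are nonzero.

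\begin{lemma}\label{rank}
Let $Q$ be a block of order $M\le\l$. Then
\begin{equation}\label{trace}
\sum_{k\in\Gamma}\|g_k^Q\|^2\lesssim\rho M^d\l^{d-1}(1+L^2),
\end{equation}
and the dimension $D$ of $\spn\{g_k^Q:k\in\Gamma\}$ satisfies
\begin{equation}\label{dim}
D\le\rho M\l^{d-1}\Big(\beta+O\Big(\frac1M+\frac M\l\Big)\Big).
\end{equation}
\end{lemma}

\begin{proof}
The sum in \eqref{trace} equals $M^d\sum_{j\in E}\|f_j\|_2^2$. Here $\|f_j\|_2^2\le1+L^2$, and $|E|\lesssim\rho\l^{d-1}$ by \eqref{count}.

Since row rank equals column rank, $D$ is the dimension of the space $\mathcal V$ spanned by the polynomials $e_tf_j$ with $t\in Q\cap\Gamma_0$, $j\in E$. We have $\mathcal V\subset\TT_V$, where $V$ is the closed $5\sqrt d$-neighborhood of $W+Q$.

Let $\mathcal B=\{a-(Ua)|_X:\ a\in\C^X\}$. In case (S) the map $a\mapsto(Ua)|_X$ is a projection of rank $N_W$, and in case (I) it is the identity. So in both cases
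$$
\dim\mathcal B\le\e N_W,\qquad\dim\TT_W|_X\ge(1-\e)N_W .
$$
Restriction to $X$ maps $\mathcal V$ into $\sum_te_t\mathcal B$, which has dimension at most $M^d\e N_W$. The space $\TT_V$ contains $e_t\TT_W$ for $t\in Q\cap\Gamma_0$. Hence the kernel of the restriction on $\TT_V$ has dimension at most $|V\cap\Gamma|-(1-\e)N_W$. Consequently,
$$
D\le|V\cap\Gamma|-|W\cap\Gamma|+(M^d+1)\e N_W .
$$
The last term is $O(\rho\l^{d-1})$, by \eqref{lam} and $N_W\lesssim\rho\l^d$.

Expanding the volume of a Minkowski sum in mixed volumes, we get
$$
\vol V-\vol W=M\l^{d-1}\sum_F\sigma(F)h_\Omega(\nu_F)+O(\l^{d-1}+M^2\l^{d-2}),
$$
where $h_\Omega$ is the support function of $\Omega$. If $z$ is the center of $\Omega$, then $h_\Omega(\nu_F)=\frac12w_F+(z,\nu_F)$. Since $\sum_F\sigma(F)\nu_F=0$, the sum above equals $\beta$. Now \eqref{dim}  follows from \eqref{count}.
\end{proof}

Fix $F\in\F$; we suppress it in the notation for the moment. Order $\Gamma$ by the value of $(\nu_F,k)$, breaking ties lexicographically. This gives a translation-invariant total order $\succ$, as in the prediction theory of Helson and Lowdenslager \cite{HL}. Let $u_k^R$ be the component of $g_k^R$ orthogonal to $\spn\{g_{k'}^R:k'\succ k\}$, and put
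$$
v(k,R)=\|u_k^R\|^2 .
$$
For a fixed $R$, the vectors $u_k^R$, $k\in\Gamma$, are pairwise orthogonal.

We compare $v$ with an area. Let $F'$ be the facet of $W$ corresponding to $F$, shifted by $3\sqrt d\,\nu_F$, and put
$$
a(k,R)=\sigma\{y\in F':\ k-y\in R\}.
$$
The function $a$ is additive in $R$. Both $a$ and $v$ are unchanged when $k$ and $R$ are shifted by the same element of $\Gamma_0$. Every translate of a block $R$ of order $m$ contains exactly $\rho\vol R$ points of $\Gamma$, so
\begin{equation}\label{mass}
A_m:=\sum_{k\in\Gamma}a(k,R)=\rho\,\vol(m\Omega)\,\sigma(F')\asymp\rho m^d\l^{d-1}.
\end{equation}

\begin{lemma}\label{super}
If a block $Q$ is partitioned into blocks $R$, then
\begin{equation}\label{sup}
\langle u_k^Q,u_k^R\rangle=v(k,R),\qquad v(k,Q)\ge\sum_Rv(k,R).
\end{equation}
Moreover, $v(k,Q)\gtrsim a(k,Q)$.
\end{lemma}

\begin{proof}
Write $u_k^Q=g_k^Q-\sum_{k'\succ k}c_{k'}g_{k'}^Q$. The part of this vector supported on $t\in R$ is $g_k^R-\sum_{k'\succ k} c_{k'}g_{k'}^R$. It differs from $u_k^R$ by a vector in $\spn\{g_{k'}^R:k'\succ k\}$, which is orthogonal to $u_k^R$. This proves \eqref{sup}.

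By \eqref{sup}, additivity and translation invariance, it suffices to prove the last assertion for $Q=\Omega$. Suppose that $a(k,\Omega)>0$. Then $k\in F'+\Omega$, and $\Omega$ has diameter at most $2\sqrt d$. Hence $k\in E$, and $(\nu_F,k)$ exceeds the maximum of $(\nu_F,\cdot)$ on $W$. In particular, no $k'\succ k$ belongs to $W$. Since $Ue_k\in\TT_W$, the coordinate $(0,k)$ of $g_k^\Omega$ equals $1$, while the same coordinate of $g_{k'}^\Omega$ vanishes for all $k'\succ k$. Therefore $v(k,\Omega)\ge1\gtrsim a(k,\Omega)$.
\end{proof}

The entropy of the facet $F$ at scale $m$ is
$$
H_F(m)=\frac1{A_m}\sum_{k:\,a(k,R)>0}a(k,R)\log\frac{v(k,R)}{a(k,R)},
$$
where $R$ is any block of order $m$.

\begin{lemma}\label{bounds}
For $m\le\l$ we have $-C\le H_F(m)\le\log(1+L^2)+C$.
\end{lemma}

\begin{proof}
The lower bound follows from Lemma \ref{super}. By Jensen's inequality, $H_F(m)\le\log\big(A_m^{-1}\sum_kv(k,R)\big)$. It remains to use $v(k,R)\le\|g_k^R\|^2$ together with \eqref{trace} and \eqref{mass}.
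\end{proof}

Now let $b\ge2$ be an integer and $M=bm$. Partition a block $Q$ of order $M$ into $b^d$ blocks $R$ of order $m$. For $k$ with $a(k,Q)>0$, put
$$
p_{k,R}=\frac{a(k,R)}{a(k,Q)},\qquad
x_k=\frac{u_k^Q}{\|u_k^Q\|},\qquad
y_k=\sum_{R:\,p_{k,R}>0}\sqrt{p_{k,R}}\;\frac{u_k^R}{\|u_k^R\|}.
$$
The vectors $x_k$ lie in the span of the $g_{k'}^Q$. The vectors $y_k$ form an orthonormal system, and $y_k$ is spread along the hyperplane containing $k-F'$ in proportion to area. The next lemma shows that the two systems are close unless the entropy grows.

\begin{lemma}\label{increment}
We have
$$
\frac1{A_M}\sum_{k:\,a(k,Q)>0}a(k,Q)\,\|x_k-y_k\|^2\le H_F(M)-H_F(m).
$$
\end{lemma}

\begin{proof}
Put $q_{k,R}=v(k,R)/v(k,Q)$. All sums over $R$ below are restricted to $p_{k,R}>0$. By \eqref{sup}, $\langle x_k,y_k\rangle=\sum_R\sqrt{p_{k,R}\,q_{k,R}}$. The inequality $2(1-s)\le-2\log s$, with $s=\sqrt{q_{k,R}/p_{k,R}}$, gives
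\begin{align*}
\|x_k-y_k\|^2&=2\sum_Rp_{k,R}\Big(1-\sqrt{\frac{q_{k,R}}{p_{k,R}}}\Big)
\le\sum_Rp_{k,R}\log\frac{p_{k,R}}{q_{k,R}}\\
&=\log\frac{v(k,Q)}{a(k,Q)}-\sum_Rp_{k,R}\log\frac{v(k,R)}{a(k,R)} .
\end{align*}
Multiply by $a(k,Q)/A_M$ and sum over $k$. The first term gives $H_F(M)$. The second gives $b^dA_mH_F(m)/A_M=H_F(m)$.
\end{proof}

We now restore the index $F$ and compare different facets.

\begin{lemma}\label{cross}
There is $C_1$, depending only on $P$, such that for $C_1\le M\le\l/C_1$ one can choose sets $K_F\subset\Gamma$, $F\in\F$, with the following properties.

{\rm(a)} $a_F(k,Q)\gtrsim M^{d-1}$ for $k\in K_F$.

{\rm(b)} The number $T=\sum_{F\in\F}|K_F|$ satisfies $T\asymp\rho M\l^{d-1}$ and $D\le(1-2\gamma)T$.

{\rm(c)} If $F,G\in\F$ are distinct and $k\in K_F$, then
$$
\sum_{k'\in K_G}|\langle y_k^F,y_{k'}^G\rangle|^2\lesssim\frac1b .
$$
The implied constants do not depend on $b$.
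\end{lemma}

\begin{proof}
Let $z$ be the center of $Q$. Let $F''$ be the set of points of $F'$ whose distance from the relative boundary of $F'$ is at least $\operatorname{diam}Q$. We take for $K_F$ the points of $\Gamma$ in the convex prism
$$
\{z+y+s\nu_F:\ y\in F'',\ |s|\le\tfrac12(1-\gamma)Mw_F\}.
$$
For $k=z+y+s\nu_F$ in this prism, $a_F(k,Q)$ is the area of the section of $Q$ by the hyperplane $(\nu_F,\cdot-z)=s$. The block $Q$ contains the open ball of radius $M/2$ about $z$ and has width $Mw_F$ in the direction $\nu_F$. By convexity, the section contains an open $(d-1)$-dimensional ball of radius $\gamma M/2$. This proves (a).

By \eqref{count},
$$
T=\rho M\l^{d-1}\Big((1-\gamma)\alpha+O\Big(\frac1M+\frac M\l\Big)\Big).
$$
By \eqref{gap}, $\beta\le(1-3\gamma)(1-\gamma)\alpha$. Comparing with \eqref{dim}, we obtain (b) if $C_1$ is large enough.

For (c), write $\tilde u$ for $u/\|u\|$. Then
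$$
\langle y_k^F,y_{k'}^G\rangle=\sum_R\sqrt{p^F_{k,R}\,p^G_{k',R}}\;\langle\tilde u_k^{F,R},\tilde u_{k'}^{G,R}\rangle .
$$
A block $R$ contributes only if it meets both $k-F'$ and $k'-G'$. The facets $F$ and $G$ are not parallel, so all such blocks lie within distance $O(m)$ of an affine subspace of codimension two. Hence there are $O(b^{d-2})$ of them. By (a), $p^G_{k',R}\lesssim m^{d-1}/M^{d-1}=b^{1-d}$. The Cauchy--Schwarz inequality now gives
$$
|\langle y_k^F,y_{k'}^G\rangle|^2\lesssim\frac1b\sum_Rp^F_{k,R}\,|\langle\tilde u_k^{F,R},\tilde u_{k'}^{G,R}\rangle|^2,
$$
where we keep only the terms with both weights positive. For each $R$, the vectors $\tilde u_{k'}^{G,R}$ are orthonormal. Summing over $k'$ by Bessel's inequality and using $\sum_Rp^F_{k,R}=1$, we get (c).
\end{proof}

\begin{lemma}\label{gain}
There are an integer $b\ge2$ and $c>0$, depending only on $P$, such that
$$
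\sum_{F\in\F}\big(H_F(bm)-H_F(m)\big)\ge c
$$
whenever $C_1\le bm\le\l/C_1$.
\end{lemma}

\begin{proof}
All sums in this proof run over the $T$ pairs $(F,k)$ with $F\in\F$ and $k\in K_F$. Let $Y=\sum\langle\cdot,y_k^F\rangle y_k^F$. The vectors belonging to one facet are orthonormal. By Lemma \ref{cross}(c), we can therefore fix $b$ so large that the Hilbert--Schmidt norm of $Y$ satisfies
$$
\|Y\|_{\rm HS}^2=\sum\sum|\langle y_k^F,y_{k'}^G\rangle|^2\le(1+\gamma)T .
$$
Let $\Pi$ be the orthogonal projection onto $\spn\{g_k^Q:k\in\Gamma\}$. It has rank $D$, and its range contains all the $x_k^F$. Hence $\|\Pi y_k^F\|^2\ge1-\|x_k^F-y_k^F\|^2$. By Lemma \ref{cross}(b),
\begin{align*}
T-\sum\|x_k^F-y_k^F\|^2&\le\operatorname{tr}(\Pi Y)\le\sqrt D\,\|Y\|_{\rm HS}\\
&\le T\sqrt{(1-2\gamma)(1+\gamma)}\le\Big(1-\frac\gamma2\Big)T .
\end{align*}
Thus $\sum\|x_k^F-y_k^F\|^2\ge\gamma T/2$. On the other hand, \eqref{mass} and Lemma \ref{cross}(a),(b) show that the weight $a_F(k,Q)/A_M$ in Lemma \ref{increment} is $\gtrsim1/T$ for $k\in K_F$. Summing that lemma over $F\in\F$ completes the proof.
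\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Lemma \ref{gain} applies with $m=b^s$ for $\log_b\l-O(1)$ consecutive integers $s$. Add these inequalities. The sum telescopes, and Lemma \ref{bounds} gives
$$
\log(1+L^2)\ge c\log\l-C=\frac c{d+1}\log\mu-C .
$$
So $L\ge\mu^\delta$ for a suitable $\delta>0$ and all large $\mu$. In the original labeling, the points of $E$ lie within distance $5\sqrt d\,\l^{-1}\max_in_i\le\max_in_i$ of $W$.
\end{proof}

From now on, frequencies carry their original labels.

\begin{proof}[Proof of Corollary \ref{samp}]
In each case we construct an operator of type (S) and apply Theorem \ref{main}.

(a) Take a uniform grid $G\subset\T^d$ so fine that the normalized $\ell_2(G)$ norm coincides with $\|\cdot\|_2$ on $\TT_W$. For each $y\in G$, extend the functional $f|_X\mapsto f(y)$ from $\TT_W|_X$ to $\ell_\infty(X)$ with norm at most $\Lambda$. This gives a map $\ell_\infty(X)\to\ell_\infty(G)$ of norm at most $\Lambda$. Compose it with the orthogonal projection of $\ell_2(G)$ onto $\TT_W$. The resulting $U$ reproduces $\TT_W$, and $\|U\|\le\Lambda$.

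(b) Testing the upper inequality on an exponential gives $\sum_xw_x\le c_2$. Let $U$ be the weighted least squares operator. Then
$$
c_1\|Ua\|_2^2\le\sum_xw_x|Ua(x)|^2\le\sum_xw_x|a_x|^2\le c_2\max_x|a_x|^2 ,
$$
so $\|U\|^2\le c_2/c_1$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{holder}]
For large $n$, Theorem \ref{main} gives a frequency $k$ of length $O(n)$ with $\|I_ne_k\|_2\ge n^\delta$. Since $\|e_k\|_{C^\alpha}\lesssim n^\alpha$, the norms of $I_n:C^\alpha\to L_2$ are unbounded. The Banach--Steinhaus theorem gives the required $f$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{riesz}]
We may assume that $0$ is an interior point of $P$. Take a smooth function $0\le\varphi\le1$ that equals $1$ on $P$ and is supported in $(1+\e)P$. Let $\psi(\xi)=\int\varphi(t)e^{2\pi i(\xi,t)}{\rm d}t$.

By the density assumption, there are arbitrarily large $s$ with the following property. For $n=s+\sqrt s$, some cube of side $s$ contains a set $\Xi'\subset\Xi$ with
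$$
(1-3\e)n^d\vol P\le|\Xi'|\le n^d\vol P .
$$
Let $X$ be the image of $n^{-1}\Xi'$ in $\T^d$, and let $W=(1+\e)nP$. By Poisson summation,
$$
\frac1{n^d}\sum_{k\in\Z^d}\varphi\Big(\frac kn\Big)\Big|\sum_{\xi\in\Xi'}c_\xi e_k\Big(\frac\xi n\Big)\Big|^2
=\sum_{j\in\Z^d}\ \sum_{\xi,\xi'\in\Xi'}c_\xi\overline{c_{\xi'}}\,\psi(\xi-\xi'+nj).
$$
The term $j=0$ is at least $A\sum|c_\xi|^2$. For $j\ne0$ we have $|\xi-\xi'+nj|\ge\sqrt s\max_i|j_i|$. Since $\psi$ decays rapidly, these terms contribute $o(1)\sum|c_\xi|^2$ as $s\to\infty$.

Thus, for large $s$, the restriction map $\TT_W\to\ell_2(X)$ has a right inverse $U$ with
$$
\|Ua\|_2^2\le\frac2{An^d}\sum_x|a_x|^2,\qquad\text{whence}\qquad\|U\|^2\le\frac{2\vol P}A .
$$
This operator is of type (I) with $C\e$ in place of $\e$, so Theorem \ref{main} gives $A\lesssim\e^{2\delta}$. By Landau's theorem \cite{La}, the frequency set of a Riesz basis in $L_2(P)$ has density at least $\vol P$. For such a set $\e$ could be taken arbitrarily small, forcing $A=0$.
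\end{proof}

We turn to zonotopes. If \eqref{norming} holds for a set of at most $N_W$ points, then the set has exactly $N_W$ points, and $\Lambda_W\le\Lambda$. So it suffices to prove inequalities of this form. The nodes in part (a) are a periodic version of the configurations of Chung and Yao \cite{CY}, and are related to those of \cite{LR}. Part (b) is a discrete, quantitative version of the induction of Debernardi and Lev \cite{DL}, which in turn builds on a method of Walnut.

\begin{proof}[Proof of Theorem \ref{zon}{\rm(a)}]
The lower bound follows from \eqref{trivial} and Theorem A.

Let $I,J$ range over the subsets of $\{1,\dots,r\}$ that index linearly independent families of the $v_i$, the empty set included. Put $\Pi_I=\sum_{i\in I}[0,v_i)$ and $g_I=|\Pi_I\cap\Z^d|$. Then $N_{n\Pi_I}=g_In^{|I|}$, and Stanley's formula \cite[Theorem 2.2]{St} states that
\begin{equation}\label{stanley}
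N_{nZ}=\sum_Ig_In^{|I|}.
\end{equation}
Fix real numbers $c_1,\dots,c_r$ such that $1,c_1,\dots,c_r$ are rationally independent, and put
\begin{gather*}
S_I=\{x\in\T^d:\ n(v_i,x)\in c_i+\Z\ \text{ for all } i\in I\},\\
G_I=\prod_{i\notin I}\big(e_{nv_i}-e^{2\pi\sqrt{-1}\,c_i}\big).
\end{gather*}
The set $S_I$ has $g_In^{|I|}$ connected components.

First let $n=1$. If $v_i$ is outside the span of $\{v_j\}_{j\in I}$, then the corresponding factor of $G_I$ is nonconstant on each component of $S_I$. If $v_i$ is in that span, then the factor has no zeros on $S_I$, by the choice of the $c_j$. So we can pick on each component a point where $G_I\neq0$. For general $n$, the map $x\mapsto nx$ takes each component of $S_I$ onto a component for $n=1$. On each component we choose one preimage of the point picked above, and call it a node of type $I$. At such nodes $|G_I|\gtrsim1$. By \eqref{stanley}, the set $X$ of all nodes has at most $N_{nZ}$ elements.

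Let $h\in\TT_{n\Pi_I}$. As a function of the variables $t_i=(v_i,x)$, $i\in I$, it has its frequencies in $[0,n)\cap g_I^{-1}\Z$ in each variable. The points $t_i\in(c_i+\Z)/n$ form the corresponding equidistant grid, whose Lebesgue constant is $O(\log n)$. Applying this in the variables indexed by $I\setminus J$, we obtain
\begin{equation}\label{oned}
\max_{S_J}|h|\lesssim(\log n)^{|I|-|J|}\max_{S_I}|h|,\qquad J\subset I .
\end{equation}

Consider $f=\sum_IG_Ih_I$ with $h_I\in\TT_{n\Pi_I}$. Then $f\in\TT_{nZ}$. Put $m_I=\max_{S_I}|h_I|$. On $S_J$ the function $G_I$ vanishes unless $J\subset I$, and $h_J$ is constant on each component. Evaluating $f$ at the nodes of type $J$ and using \eqref{oned}, we get
$$
m_J\lesssim\max_X|f|+\sum_{I\supsetneq J}(\log n)^{|I|-|J|}m_I .
$$
Downward induction on $|J|$ gives $m_J\lesssim(\log n)^{d-|J|}\max_X|f|$. Now \eqref{oned} with $J=\varnothing$ yields
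$$
\|f\|_\infty\lesssim\sum_I\|h_I\|_\infty\lesssim\log^dn\,\max_X|f| .
$$
In particular, the map $(h_I)\mapsto f$ is injective. By \eqref{stanley} it is onto $\TT_{nZ}$, and the upper bound follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{zon}{\rm(b)}]
In this proof the constants depend on $r$ and $d$. We argue by induction on $r$, in all dimensions at once. If $Z$ is a point, then $\Lambda_Z=1$. Otherwise write $Z=Z'+[0,v]$, where $v$ is a longest generator, and let $v=gu$ with $g\in\N$ and $u$ primitive.

Let $\pi$ be a matrix whose rows form a reduced basis of the lattice $u^\perp\cap\Z^d$. Its entries are $O(n)$, and it maps $\Z^d$ onto $\Z^{d-1}$ with kernel $\Z u$. The image $\pi Z=\pi Z'$ is a lattice zonotope with $r-1$ generators of length $O(n^2)$. Let $X'$ and $X''$ be node sets for $Z'$ and $\pi Z$ given by the induction hypothesis, with constants $\Lambda',\Lambda''\le C\log^Cn$.

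Every lattice line parallel to $u$ that meets $Z$ contains exactly $g$ points of $\Sigma=(Z\setminus Z')\cap\Z^d$, and they are consecutive. Hence
\begin{equation}\label{cnt}
N_Z=gN_{\pi Z}+N_{Z'},
\end{equation}
and the points of $\Sigma$ are pairwise incongruent modulo $v$. Repeated use of the identity $e_k=e_{k+v}-(e_v-1)e_k$ shows that each $f\in\TT_Z$ can be written as
$$
f=f_1+(e_v-1)f_2,\qquad f_1\in\TT_\Sigma,\quad f_2\in\TT_{Z'} .
$$
Put $\eta=v/|v|^2$. Then $|(\eta,k)|\le r$ on $Z$, so Bernstein's inequality gives
\begin{equation}\label{bern}
\|\partial_\eta h\|_p\le2\pi r\|h\|_p,\qquad h\in\TT_Z,\quad p=1,\infty .
\end{equation}

The subgroup $S=\{x\in\T^d:(v,x)\in\Z\}$ consists of $g$ cosets of the subtorus $\pi^{\mathsf T}\T^{d-1}$. On each coset, $f$ restricts to an element of $\TT_{\pi Z}$. We place a copy of $X''$ on each coset. Next, with $s=1/(4\pi r\Lambda')$, we move each point $x\in X'$ by $\pm s\eta$, choosing the sign so that $\dist((v,x),\Z)\ge s$ after the move. By \eqref{bern}, the moved set satisfies \eqref{norming} for $\TT_{Z'}$ with constant $2\Lambda'$, and $|e_v-1|\ge4s$ on it. Let $X$ be the union of all these nodes. By \eqref{cnt}, $|X|\le N_Z$.

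Suppose that $|f|\le1$ on $X$. Then $|f_1|=|f|\le\Lambda''$ on $S$. The exponentials $e_k$, $k\in\Sigma$, are orthonormal for the Haar probability measure of $S$, so
$$
f_1(y)=\int_Sf(x)\,\mathcal D_\Sigma(y-x)\,{\rm d}x .
$$
The map $(x,t)\mapsto x+t\eta$ carries the product measure on $S\times[0,1]$ to the Haar measure of $\T^d$. Since $|\phi(0)|\le\int_0^1(|\phi|+|\phi'|)$ for smooth $\phi$, inequality \eqref{bern} gives
$$
\int_S|\mathcal D_\Sigma(y-x)|\,{\rm d}x\le\|\mathcal D_\Sigma\|_1+\|\partial_\eta\mathcal D_\Sigma\|_1\lesssim\mathcal L_Z+\mathcal L_{Z'} .
$$
Each of $Z$ and $Z'$ is an intersection of $O(1)$ slabs $\{\xi:(a,\xi)\in I\}$, where $a\in\Z^d$ and $I$ is an interval of length $n^{O(1)}$. On $\Z^d$, the indicator of such a slab is the Fourier transform of a measure of norm $O(\log n)$, namely the image of a one-dimensional Dirichlet kernel. Therefore $\mathcal L_Z+\mathcal L_{Z'}\le C\log^Cn$, and so $\|f_1\|_\infty\le C\log^Cn$.

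Finally, evaluation at the moved points gives $\|f_2\|_\infty\le2\Lambda'(1+\|f_1\|_\infty)/(4s)$. Thus $\|f\|_\infty\le C\log^Cn$ with a new constant $C$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{plane}]
A centrally symmetric polygon is a translate of the zonotope generated by half of its edge vectors, one from each opposite pair. Part (a) therefore follows from Theorem \ref{zon}(a) and Corollary \ref{samp}(a).

For (b), suppose first that $P$ is symmetric. Round the generators and the translation vector of $nP$ to $\Z^2$. This gives a polygon $W_n$ at bounded distance from $nP$, and Theorem \ref{zon}(b) applies to it.

Now suppose that $P$ is not symmetric, and let $W_n$ be convex and within distance $s$ of $nP$. Then $W_n$ contains a translate of $(n-Cs)P$ and is contained in a translate $W$ of $(n+Cs)P$. Hence $N_{W_n}\ge(1-\e)N_W$ with $\e\lesssim(s+1)/n$. Lagrange interpolation onto $\TT_{W_n}$ is then an operator of type (I) for $W$. By Theorem \ref{main}, $\Lambda_{W_n}\gtrsim(n/(s+1))^\delta$ for large $n$.
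\end{proof}

\begin{thebibliography}{99}

\bibitem{BSS} J. Batson, D.A. Spielman, N. Srivastava, {\it Twice-Ramanujan sparsifiers}, SIAM J. Comput. \textbf{41} (2012), 1704--1721.

\bibitem{Be} E.S. Belinsky, {\it Behavior of the Lebesgue constants of certain methods of summation of multiple Fourier series}, Metric Questions of the Theory of Functions and Mappings, Naukova Dumka, Kiev, 1977, 19--39 (Russian).

\bibitem{Pad} L. Bos, M. Caliari, S. De Marchi, M. Vianello, Y. Xu, {\it Bivariate Lagrange interpolation at the Padua points: the generating curve approach}, J. Approx. Theory \textbf{143} (2006), 15--25.

\bibitem{CCS} A. Chkifa, A. Cohen, C. Schwab, {\it High-dimensional adaptive sparse polynomial interpolation and applications to parametric PDEs}, Found. Comput. Math. \textbf{14} (2014), 601--633.

\bibitem{CY} K.C. Chung, T.H. Yao, {\it On lattices admitting unique Lagrange interpolations}, SIAM J. Numer. Anal. \textbf{14} (1977), 735--743.

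\bibitem{DL} A. Debernardi, N. Lev, {\it Riesz bases of exponentials for convex polytopes with symmetric faces}, J. Eur. Math. Soc. \textbf{24} (2022), 3017--3029.

\bibitem{DEKL} P. Dencker, W. Erb, Yu. Kolomoitsev, T. Lomako, {\it Lebesgue constants for polyhedral sets and polynomial interpolation on Lissajous--Chebyshev nodes}, J. Complexity \textbf{43} (2017), 1--27.

\bibitem{HL} H. Helson, D. Lowdenslager, {\it Prediction theory and Fourier series in several variables}, Acta Math. \textbf{99} (1958), 165--202.

\bibitem{HH} P.-A. Hofmann, M. Hecht, {\it Multivariate Lebesgue bounds for Leja-type lower grids}, arXiv:2610.40177.

\bibitem{Hu} X. Huang, {\it Polynomial spaces are locally Paley--Wiener: spectral geometry and sampling redundancy}, arXiv:2611.25844.

\bibitem{KL} Yu. Kolomoitsev, E. Liflyand, {\it Asymptotics of the Lebesgue constants for a $d$-dimensional simplex}, arXiv:2004.12236.

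\bibitem{Ko} M.N. Kolountzakis, {\it Non-symmetric convex domains have no basis of exponentials}, Illinois J. Math. \textbf{44} (2000), 542--550.

\bibitem{La} H.J. Landau, {\it Necessary density conditions for sampling and interpolation of certain entire functions}, Acta Math. \textbf{117} (1967), 37--52.

\bibitem{LR} Yu.I. Lyubarskii, A. Rashkovskii, {\it Complete interpolating sequences for Fourier transforms supported by convex symmetric polygons}, Ark. Mat. \textbf{38} (2000), 139--170.

\bibitem{NP} F. Nazarov, A. Podkorytov, {\it On the behavior of the Lebesgue constants for two dimensional Fourier sums over polygons}, Algebra i Analiz \textbf{7} (1995), 214--238 (Russian).

\bibitem{OC} J. Ortega-Cerd\`a, {\it There are no Riesz bases of exponentials in balls and triangles}, arXiv:2609.18426.

\bibitem{Sch} R. Schneider, {\it Convex Bodies: The Brunn--Minkowski Theory}, 2nd ed., Cambridge Univ. Press, 2014.

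\bibitem{S} M.A. Skopina, {\it Lebesgue constants of multiple polyhedron sums of de la Vall\'ee-Poussin}, Zap. Nauchn. Sem. LOMI \textbf{125} (1983), 154--165 (Russian).

\bibitem{St} R.P. Stanley, {\it A zonotope associated with graphical degree sequences}, Applied Geometry and Discrete Mathematics, DIMACS Ser. \textbf{4}, Amer. Math. Soc., 1991, 555--570.

\bibitem{SV} L. Szili, P. V\'ertesi, {\it On multivariate projection operators}, J. Approx. Theory \textbf{159} (2009), 154--164.

\bibitem{Wan} Z. Wan, {\it Sets with no Riesz bases of exponentials}, arXiv:2609.16674.

\bibitem{Z} A. Zygmund, {\it Trigonometric Series}, 2nd ed., Cambridge Univ. Press, 1959.

\end{thebibliography}
\end{document}
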